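# Near-Linear Time Parameterized Algorithms for Multicut, Directed Multiway Cut and Directed Subset Feedback Vertex Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Multicut, one has to separate given pairs of vertices in an undirected graph by deleting at most $k$ vertices. Lokshtanov, Ramanujan and Saurabh, who solved Directed Feedback Vertex Set in linear time for fixed $k$, applied their method to Multicut as well, but the resulting bound is still more than quadratic in the input size $m$. We give randomized algorithms running in time $k^{O(k)}m\log m$ for Multicut and Directed Multiway Cut, and in time $k^{O(k^2)}m\log m$ for Directed Subset Feedback Vertex Set. To our knowledge, these are the first fixed-parameter algorithms for these problems with subquadratic dependence on $m$.

All three follow from one general theorem. In any digraph with a sink $t$, the important $v$–$t$ cuts of size at most $k$ can be listed for *all* vertices $v$ together in expected time $k^{O(k)}m\log m$. This makes the shadow removal technique of Marx and Razgon run in near-linear time.

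## 1 Introduction

Graph separation problems ask for a few vertices or edges whose removal destroys a prescribed family of paths or cycles. Many of the main techniques of parameterized complexity were developed for them. The best known such problem is the following.

> **Multicut**
> *Instance:* An undirected graph $G$, a set of vertex pairs called *requests*, and an integer $k$.
> *Parameter:* $k$
> *Question:* Is there a set of at most $k$ vertices that meets every path between the two ends of a request?

We also study two directed problems. In **Directed Multiway Cut**, we delete at most $k$ non-terminal vertices so that no terminal can reach another terminal. In **Directed Subset Feedback Vertex Set** (DSFVS), we delete at most $k$ vertices so that no cycle passes through a vertex from a given set of *special* vertices. When all vertices are special, this is Directed Feedback Vertex Set (DFVS). Throughout, $m$ is the total size of the input, and running times are stated for $k\ge2$.

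Multicut was shown to be fixed-parameter tractable by Marx and Razgon [17] and by Bousquet, Daligault and Thomassé [1]. The former introduced *shadow removal*, which then led to algorithms for Directed Multiway Cut [5] and DSFVS [4]. Chu et al. [6] recently improved the dependence on $k$ for all three problems. We obtain the same dependence on $k$ together with a near-linear dependence on $m$.

**Theorem 1.** *There are randomized algorithms for Multicut and Directed Multiway Cut running in time $k^{O(k)}m\log m$, and for DSFVS running in time $k^{O(k^2)}m\log m$. They output only valid solutions, and on a yes-instance they find one with probability at least $1/2$.*

| Problem | Earlier bounds | This paper |
|---|---|---|
| Multicut | $2^{O(k^3)}mn\log n$ [15], $\;k^{O(k)}n^{O(1)}$ [6] | $k^{O(k)}m\log m$ |
| Directed Multiway Cut | $k^{O(k)}n^{O(1)}$ [6] | $k^{O(k)}m\log m$ |
| DSFVS | $k^{O(k^2)}n^{O(1)}$ [6] | $k^{O(k^2)}m\log m$ |

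*Table 1: Running times on inputs with $n$ vertices and size $m$.*

The same bounds hold for the edge-deletion versions: subdivide every edge and replace each deletable original vertex by $k+1$ twins.

Theorem 1 rests on a result about important cuts [16], which are defined in Section 2. The standard algorithm lists those of a single vertex in linear time for fixed $k$. We list those of all vertices with only a logarithmic overhead.

**Theorem 2.** *Given a digraph in which some arcs may be declared unbreakable, a vertex $t$ and an integer $k$, one can list, for every vertex $v\ne t$, all important $v$–$t$ cuts of size at most $k$. The output is always correct, and the expected running time is $k^{O(k)}m\log m$.*

**Dependence on the input size.** Linear-time parameterized algorithms are known for Odd Cycle Transversal and Almost 2-SAT [12, 18] and for Node Multiway Cut [13]. Lokshtanov, Ramanujan and Saurabh [15] added DFVS to this list, speeding up the algorithm of Chen et al. [3] by removing the factor of $n$ caused by iterative compression. They removed the same factor for Multicut and DSFVS. For these problems a second factor of $n$ remains, because shadow removal examines the important cuts of every vertex separately. Theorem 2 replaces this factor by a logarithm. Unlike the DFVS algorithm of [15], ours are randomized and are not strictly linear.

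**Methodology.** We compute the cuts in order of increasing size. For each size we process the vertices in random order, and every graph search halts at the first vertex that has already been processed. The searches for the $i$-th vertex then have expected length proportional to $m/i$.

The difficulty is that a search may halt on the wrong side of the unknown cut. However, a processed vertex on that side has an important cut of its own that is a subset of the unknown cut, so its list reveals one of the missing arcs. If instead all searches halt beyond the cut, a local flow computation reveals a missing arc. In both cases we can branch over $O(k^2)$ arcs.

Turning processed vertices into sinks is reminiscent of the algorithm of Hao and Orlin [11]. Local augmenting paths appear in [2, 9], and the harmonic bound for a random order appears in [7]. The applications follow the outlines of [17, 5, 4], with each step reworked to run in linear time.

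## 2 Preliminaries

**Networks.** A *network* is a digraph $D$ with a sink $t$, in which every arc is *breakable* or *unbreakable*. For $X\subseteq V(D)\setminus\{t\}$, let $\partial X$ be the set of arcs leaving $X$. Put $d(X)=|\partial X|$ if all these arcs are breakable, and $d(X)=\infty$ otherwise. This function is submodular:
$$d(X\cup Y)+d(X\cap Y)\le d(X)+d(Y).$$

Let $B$ be a set of breakable arcs. We write $R(v,B)$ for the set of vertices reachable from $v$ in $D-B$, and $\mathrm{sh}(B)$ for the set of vertices that cannot reach $t$ in $D-B$. Note that $\partial\,\mathrm{sh}(B)\subseteq B$. We call $B$ a *cut of $v$* if $v\in\mathrm{sh}(B)$.

**Definition 2.1.** An inclusion-minimal cut $B$ of $v$ is *important* if no cut $B'\ne B$ of $v$ satisfies $|B'|\le|B|$ and $R(v,B')\supseteq R(v,B)$.

A vertex has at most $4^k$ important cuts of size at most $k$ [8, Chapter 8].

**Definition 2.2.** A set $X\subseteq V(D)\setminus\{t\}$ is *closed* if $d(X)<\infty$ and $d(Y)>d(X)$ whenever $X\subsetneq Y\subseteq V(D)\setminus\{t\}$.

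A closed set satisfies $X=\mathrm{sh}(\partial X)$.

**Lemma 2.1.**

(a) *Every set $A$ with $d(A)<\infty$ lies in a closed set $X$ with $d(X)\le d(A)$.*

(b) *If $B$ is an important cut of some vertex, then $\mathrm{sh}(B)$ is closed and $\partial\,\mathrm{sh}(B)=B$.*

(c) *If $X$ is closed and $u\in X$, then $\partial R(u,\partial X)$ is an important cut of $u$ contained in $\partial X$.*

(d) *If $X$ is closed and $B_0\subseteq\partial X$, then $u\in\mathrm{sh}(B_0)$ if and only if $u$ has an important cut contained in $B_0$.*

(e) *For every minimal cut $B$ of $v$, there is an important cut $B'$ of $v$ with $|B'|\le|B|$ and $R(v,B')\supseteq R(v,B)$.*

*Proof.* (a) Take a largest superset of $A$ among those minimizing $d$.

(b) Let $B$ be an important cut of $v$. Minimality gives $\partial\,\mathrm{sh}(B)=B$. If $Y\supseteq\mathrm{sh}(B)$ and $d(Y)\le|B|$, then $R(v,\partial Y)\supseteq R(v,B)$. Hence $\partial Y=B$, and so $Y\subseteq\mathrm{sh}(B)$.

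(c) Let $R=R(u,\partial X)$ and $L=\partial R\subseteq\partial X$. The heads of $L$ reach $t$ in $D-\partial X$, so $L$ is a minimal cut of $u$. Let $L'$ be a cut of $u$ with $|L'|\le|L|$ and $R':=R(u,L')\supseteq R$. All arcs of $L$ leave $X\cap R'$, so submodularity gives $d(X\cup R')\le d(X)$. Thus $R'\subseteq X$, whence $L\subseteq\partial R'\subseteq L'$ and $L'=L$.

(d) If $u\in\mathrm{sh}(B_0)$, take $L$ as in (c). An arc of $L\setminus B_0$ would lie on a $u$–$t$ path avoiding $B_0$, so $L\subseteq B_0$. The converse is immediate.

(e) Apply (a) to $R(v,B)$, and then apply (c). ∎

The next lemma is essentially the hitting-set lemma for important separators of Korhonen and Lokshtanov [14]. We include a proof because Section 5 uses a local version of it.

**Lemma 2.2.** *If $u\notin\mathrm{sh}(B_0)$, then some set of at most $k$ breakable arcs, disjoint from $B_0$, meets every important cut of $u$ of size at most $k$.*

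*Proof.* Take a path $u=v_0,\dots,v_l=t$ avoiding $B_0$. Let $\lambda_i$ be the minimum of $d(Y)$ over $Y\supseteq\{v_0,\dots,v_i\}$, with $\lambda_l=\infty$. Select the breakable arcs $v_{i-1}v_i$ with $\lambda_{i-1}\le k$ and $\lambda_{i-1}<\lambda_i$. There are at most $k$ of them, since $\lambda_0\ge1$.

Let $B$ be an important cut of $u$ with $|B|\le k$. Let $X=\mathrm{sh}(B)$, and let $v_{i-1}v_i$ be the first arc of the path leaving $X$. Then $\lambda_{i-1}\le k$. If $\lambda_i=\lambda_{i-1}$, a set $Y$ attaining $\lambda_i$ satisfies $d(X\cap Y)\ge d(Y)$, so $d(X\cup Y)\le d(X)$. As $v_i\in Y\setminus X$, this contradicts Lemma 2.1(b). So this arc of $B$ was selected. ∎

**Known linear-time algorithms.** Node Multiway Cut is the undirected version of Directed Multiway Cut. Its *linear program* minimizes $\sum x_v$ over weights $x\ge0$ that vanish on terminals and give weight at least $1$ to every path between distinct terminals. If feasible, it has a half-integral optimum [10].

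**Proposition 2.1.**

(i) *Node Multiway Cut can be solved in time $O(2^kkm)$* [13].

(ii) *In time $O(km)$ one can find a half-integral optimum of its linear program, or conclude that no solution has value at most $k$* [13].

(iii) *In time $4^kk^{O(1)}m$ one can find at most $k$ clauses whose deletion makes a 2-CNF formula satisfiable, if they exist* [12, 18].

In (ii) we may force $x_v=0$ on any set of vertices by replacing each of them with $2k+1$ twins.

## 3 The algorithm for all important cuts

The core of Theorem 2 is the following lemma, whose proof we defer to Section 5.

**Lemma 3.1.** *Let $D$ be a network with $n$ vertices and out-degrees at most $2$, and let $j\ge1$. Given the important cuts of size less than $j$ of all vertices, one can compute those of size $j$ in expected time $(2j)^{O(j)}n\log n$.*

*Proof of Theorem 2.* Attach to each vertex of out-degree more than $2$ a new path of unbreakable arcs, and distribute its outgoing arcs along that path. The new network has $O(m)$ vertices and out-degrees at most $2$. The important cuts of the original vertices are unchanged. The empty cut is important exactly for the vertices that cannot reach $t$. Now apply Lemma 3.1 for $j=1,\dots,k$. ∎

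**Shadow removal.** Let $D$ be a digraph with terminals $W$ and deletable vertices $V^*\subseteq V(D)\setminus W$. The *shadow* of $S\subseteq V^*$ is the set of vertices of $D-S$ that cannot reach $W$ in $D-S$.

Form a network by splitting each vertex $v$ into an arc $v^-v^+$, which is breakable exactly when $v\in V^*$. Add unbreakable arcs $u^+v^-$ for all arcs $uv$ of $D$, and $w^+t$ for all $w\in W$. Call $S\subseteq V^*$ *closest* if $B_S=\{s^-s^+:s\in S\}$ equals $\partial X$ for some closed set $X$. Lemma 2.1(a), applied to $\mathrm{sh}(B_{S_0})$, gives the following.

**Observation 3.1.** *For every $S_0\subseteq V^*$ there is a closest set $S$ with $|S|\le|S_0|$ that meets every path from $S_0$ to $W$.*

**Theorem 3.** *In expected time $k^{O(k)}m\log m$ one can sample a set $Z\subseteq V(D)\setminus W$ with the following property. For every closest set $S$ with $|S|\le k$, with probability at least $(e(k+1))^{-k}$, the set $Z$ contains the shadow of $S$ and is disjoint from $S$.*

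A success probability of $k^{-O(k)}$ was first obtained in [6]. The running time is what is new here.

*Proof.* Apply Theorem 2 to the split network. Color each breakable arc red independently with probability $p=1/(k+1)$. Put $v$ in $Z$ if $v^+$ has an entirely red important cut of size at most $k$.

If $B_S$ is red, then $Z$ contains the shadow of $S$ by Lemma 2.1(c). For $s\in S$ we have $s^+\notin\mathrm{sh}(B_S)$. By Lemma 2.2, there are at most $k$ arcs outside $B_S$ such that $s\notin Z$ if none of them is red. All these conditions hold together with probability at least $p^k(1-p)^{k^2}\ge(e(k+1))^{-k}$. ∎

When the event of Theorem 3 occurs, we say that $Z$ is *good for $S$*.

## 4 Applications

We now prove Theorem 1. Solutions can be checked in linear time. It therefore suffices to find one with probability $k^{-O(k)}$ (for DSFVS, $k^{-O(k^2)}$) in expected time $k^{O(k)}m\log m$. Repetition and a time cutoff then give the stated guarantees.

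**1. Application to Directed Multiway Cut.** Let $W$ be the set of terminals. The *core* of a solution $S$ consists of the vertices lying on walks from $W$ to $W$ in $D-S$. Each of them is in the strong component of a unique terminal.

Take a solution of size at most $k$ whose core $C$ is inclusion-minimal, and apply Observation 3.1 to obtain a closest set $S_1$. Every $W$–$W$ walk avoiding $S_1$ also avoids the original solution. So $S_1$ is a solution, and its core is $C$. Sample $Z_1$ and suppose it is good for $S_1$.

Now reverse the digraph and make $Z_1$ undeletable. In the same way, we obtain a solution $S_2$ with core $C$ that is closest in the reversed digraph and meets every path of $D$ from $W$ to $S_1$. Sample $Z_2$ in the reversed digraph, suppose it is good for $S_2$, and let $Z=Z_1\cup Z_2$.

The set $Z$ avoids $S_2$ and contains every vertex $v\notin C\cup S_2$. Indeed, if $v$ is not in the shadow of $S_1$, then every path from $W$ to $v$ meets $S_1$. Every such path then meets $S_2$, so $v\in Z_2$.

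For $x\notin Z$, let $I(x)=O(x)=\{x\}$. For $x\in Z$, consider the vertices outside $Z$ that reach $x$ by a path otherwise contained in $Z$. Let $I(x)$ consist of $k+1$ of them, or of all of them if there are fewer. Define $O(x)$ symmetrically using paths from $x$. These sets can be computed in time $k^{O(1)}m$ by propagating vertex names along arcs, with each vertex accepting and forwarding at most $k+1$ distinct names.

Let $H$ be the undirected graph on $V(D)\setminus Z$ that joins all of $I(x)$ to all of $O(y)$ whenever $x=y$ or $xy$ is an arc, omitting loops. It has size $O(k^2m)$.

The set $S_2$ is a multiway cut of $H$. An edge of $H-S_2$ joins two core vertices, one of which reaches the other in $D-S_2$, so they belong to the same terminal.

Conversely, let $S$ be a multiway cut of $H$ with $|S|\le k$. Consider a path $a,z_1,\dots,z_r,b$ of $D-S$ with $a,b\notin Z$ and all $z_i\in Z$. Each $I(z_i)$ contains $a$ or has $k+1$ elements, so it contains some $a_i\notin S$. Similarly, choose $b_i\in O(z_i)\setminus S$. Consecutive terms of $a,b_1,a_1,\dots,b_r,a_r,b$ are equal or adjacent in $H-S$. Hence $S$ is a solution for $D$. Proposition 2.1(i), applied to $H$, completes the algorithm.

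**2. Reducing to compression.** For Multicut and DSFVS we need a solution of size $O(k)$ to start from. We obtain it by the recursion of [15].

First make the deletions forced by requests $vv$ and by loops at special vertices. Call a component (for DSFVS, a strong component) *bad* if the empty set does not solve the instance it induces. We use Lemma 3.1 of [15], in the form in which it is applied in Sections 3 and 4 of that paper.

**Proposition 4.1** [15]. *Let $Q$ be an instance of either problem consisting of one bad component, and let $k\ge1$. In time $O(k^2|Q|)$ one can find a set $U$ with $|U|\le2k+2$ for which one of the following holds.*

- *$Q-U$ has no bad component, or has at least two.*
- *$Q-U$ has one bad component, of size at most $|Q|/2$.*
- *If $Q$ has a solution of size at most $k$, then $Q-U$ has one of size at most $k-1$.*

Given $(Q,k)$, discard all components that are not bad. Return the empty set if nothing remains, and otherwise fail if $k=0$. Put $U=\emptyset$ if several components remain, and otherwise compute $U$ by the proposition.

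If $Q-U$ has several bad components, recurse with parameter $k-1$ on one of them and on the union of the others. If it has just one, recurse on it, with parameter $k$ if its size is at most $|Q|/2$ and with $k-1$ otherwise. On a yes-instance, all recursive instances are yes-instances. Their solutions together with $U$ form a solution of size at most $4k+2$, which we pass to the compression algorithm.

There are at most $2^d$ calls at depth $d$, of total size at most $m\cdot\min(1,2^{k-d})$. Repeating their compression step $O(d+1)$ times lowers its failure probability from $1/2$ to $4^{-d-1}$. The total failure probability is then at most $1/2$, and the running time grows by a factor $O(k^2)$. So we may assume that a solution of size $O(k)$ is given.

**3. Application to Multicut.** Guess which vertices of the given solution belong to the desired one, and delete them together with their requests. Guess how the others are partitioned among the components left by the desired solution, and identify each class into one undeletable terminal. There are $k^{O(k)}$ guesses.

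The resulting terminal set $W$ meets every path between the ends of a request. We seek a multicut that avoids $W$ and also separates the terminals from each other. Every path to be hit contains a terminal, so by Observation 3.1 there is a closest such solution $S$.

Sample $Z$, suppose it is good for $S$, and make it undeletable. Abandon the trial if a request has both ends in one component of $G[Z]$. For $u\notin Z$, put $\phi(u)=\{u\}$. For $u\in Z$, let $\phi(u)$ consist of $k+1$ neighbors of its component in $G[Z]$, or of all of them if there are fewer. Replace each request $uv$ by the requests in $\phi(u)\times\phi(v)$.

A *labeled solution* deletes at most $k$ deletable vertices and labels every remaining component by a terminal. Each terminal must get its own label, and each request with no deleted end must get two different labels. A labeled solution is *anchored* if every undeleted request end lies in the component of a terminal.

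The set $S$ gives an anchored solution, because the new request ends avoid $Z$ and hence avoid the shadow of $S$. Conversely, every labeled solution is a multicut for the old requests. If the ends of an old request $uv$ stayed connected, then their component would contain a vertex of $\phi(u)$ and a vertex of $\phi(v)$, and these would get the same label.

It remains to prove the following linear-time version of the reduction to bipedal instances in [17]. Here $N(\cdot)$ and $N[\cdot]$ denote open and closed neighborhoods.

**Lemma 4.1.** *If $|W|=O(k)$ and an anchored solution exists, then a labeled solution can be found in time $k^{O(k)}m$.*

*Proof.* By adding isolated terminals, assume $|W|\ge2$. We branch using two operations: *deleting* a vertex, which lowers $k$ by one, and *assigning* a vertex to a terminal, which identifies the two. Labeled solutions lift back through both operations. An anchored solution stays anchored if the operation agrees with it.

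Let $\mu$ be twice the optimum of the multiway cut program, with weight $0$ on undeletable vertices. Discard the branch if $\mu>2k$. A deletion lowers $\mu$ by at most $2$, and an assignment does not lower it.

Call $F$ *isolating* for $w$ if $F\cap W=\{w\}$ and $N(F)$ is deletable. Let $\lambda_w$ be the minimum of $|N(F)|$ over such sets. Let $F_w$ be the unique maximal set attaining it, which can be found by at most $k+1$ searches for augmenting paths or, if $\lambda_w>k$, the branch discarded. Half the sum of the indicator vectors of the sets $N(F_w)$ is feasible, so $\sum_w\lambda_w\ge\mu$.

**Case 1: some vertex $v$ has positive weight in every optimum.** We can detect such a vertex by forcing weight $0$, in turn, on each vertex in the support of one half-integral optimum. Branch on deleting $v$ or assigning it to each terminal. Any feasible solution after an assignment is feasible before it with $x_v=0$. So every assignment increases $\mu$.

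**Case 2: there is no such vertex.** We first show that $\sum_w\lambda_w=\mu$, by the argument of [10]. Averaging optima gives an optimum with all weights below $1$. Let $A_w$ be the set reachable from $w$ through vertices of weight $0$. It is isolating, and the sets $N(A_w)$ are pairwise disjoint.

By complementary slackness, an optimal fractional packing of paths between terminals saturates these sets and uses only paths of weight exactly $1$. Such a path can meet $\bigcup_w N(A_w)$ only in its first and last vertices of positive weight. Otherwise we could leave it at an intermediate vertex and obtain a path of weight less than $1$ between distinct terminals. Therefore $\sum_w\lambda_w\le\sum_w|N(A_w)|\le\mu$.

Let $M=\bigcup_wN(F_w)$, so that $|M|\le2k$, and let
$$E_w=F_w\setminus\bigcup_{w'\ne w}N[F_{w'}].$$
A vertex of $N(E_w)$ lies in $N[F_w]\cap M$ and in no $F_{w'}$ with $w'\ne w$. In particular, $E_w$ is isolating.

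Let $a(v)$ count the sets $N(E_w)$ containing $v$, and let $b(v)$ count the sets $N(F_w)$ containing $v$. If $a(v)=1$, then $b(v)\ge1$. If $a(v)\ge2$, then $v$ lies in no $F_w$, so again $a(v)\le b(v)$. Since $\sum_v a(v)\ge\sum_w\lambda_w=\sum_v b(v)$, we conclude that $a=b$.

It follows that each $v\in M$ lies in at most one $F_w$. If it lies in one, we call $w$ its *default*. In that case $b(v)=a(v)=1$, so $v$ lies in exactly two of the sets $N[F_{w'}]$. We create the following branches.

- For each $v\in M$, delete $v$.
- For each $v\in M$ and each $w$ with $v\notin F_w$, assign $v$ to $w$. This increases $\lambda_w$ and decreases no other $\lambda_{w'}$.
- If every vertex of $M$ has a default, assign all of $M$ to their defaults. This branch is a leaf.

These branches are exhaustive. If an assignment of the second kind is followed by Case 2 again, then it has increased $\mu$. So the nonnegative integer $4k-\mu$ drops within every two steps. The search tree has depth $O(k)$ and degree $O(k^2)$.

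**Solving a leaf.** Consider a component $C$ of $G-W-M$ before the default assignments. If $C$ has a neighbor in $F_w$, then $C\subseteq F_w$. If this happened for three terminals, any neighbor of $C$ would lie in three sets $N[F_w]$. That is impossible both for a terminal and for a vertex with a default. So after the assignments, each component of $G-W$ is adjacent to at most two terminals.

Give each such component a two-element domain of labels that includes its adjacent terminals. An anchored solution respects these domains, once its components without terminals are relabeled.

For each non-terminal $v$ with domain $\{a,b\}$, introduce variables $[v\ne a]$ and $[v\ne b]$ and the clause $\neg[v\ne a]\vee\neg[v\ne b]$. Deleting this clause represents deleting $v$. A terminal $w$ has domain $\{w\}$, and $[w\ne w]$ is the constant false. Whenever an edge or request $uv$ forbids the pair of labels $(a,b)$, add the clause $[u\ne a]\vee[v\ne b]$. Repeat every clause $k+1$ times, except those representing deletable vertices. Proposition 2.1(iii) now solves the leaf. ∎

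**4. Application to Directed Subset Feedback Vertex Set.** Call a closed walk *special* if it contains a special vertex. Such a walk exists if and only if a special cycle does. After guessing the intersection with the given solution, we have a solution $W$ of size $O(k)$ and know that some solution of size at most $k$ avoids $W$.

Remove from the set $W$ all vertices that lie on no special closed walk. If $W$ becomes empty, we are done. Otherwise we show how to pick, with probability $k^{-O(k)}$, a vertex belonging to a solution of size at most $k$ that avoids $W$. Deleting it and repeating at most $k$ times proves the bound.

Every special cycle meets $W$, so by Observation 3.1 there is a closest solution $S$. Sample $Z$ and suppose it is good for $S$. Choose a strong component of $D-S$ that meets $W$ and reaches no other vertex of $W$, and guess its intersection $W'$ with $W$.

Following [4], build a digraph $D'$ on $(V(D)\times\{0,1\})\cup\{s,t\}$. For each arc $uv$ and each $i\in\{0,1\}$, add an arc from $(u,i)$ to $(v,1)$ if $v$ is special, and to $(v,i)$ otherwise. Add arcs from $s$ to $(w,0)$ for $w\in W'$, and from $(v,1)$ to $t$ for $v\notin Z$. The deletable vertices are the copies of vertices outside $W\cup Z$. We treat vertex cuts as arc cuts by splitting, and write $\pi$ for the projection to $V(D)$.

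The copies of $S$ separate $s$ from $t$. Otherwise $D-S$ has a walk from $W'$ through a special vertex to some $v\notin Z$. This vertex reaches $W$, and hence $W'$, which gives a special closed walk in $D-S$.

Let $Y$ be a minimal cut consisting of copies of $S$. It is nonempty because each vertex of $W'$ lies on a special closed walk, and $|Y|\le2k$. By Lemma 2.1(e), there is an important cut $Y'$ of $s$ with $|Y'|\le|Y|$ such that every vertex of $Y\setminus Y'$ is reachable from $s$ in $D'-Y'$.

If $Y$ contains some $(x,1)$, then so does $Y'$, because $(x,1)$ has an arc to $t$. In this case $\pi(Y')$ meets $S$.

Otherwise, $S'=(S\setminus\pi(Y))\cup\pi(Y')$ has size at most $k$, and we claim it is a solution. A special cycle in $D-S'$ would contain some $x\in\pi(Y)\setminus\pi(Y')$. In $D'-Y'$ we could then go from $s$ to $(x,0)$, follow the cycle to $(x,1)$, and reach $t$, a contradiction.

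In both cases, a suitable vertex lies in the projection of an important cut of $s$ of size at most $2k$. These projections contain at most $2k\cdot16^k$ vertices, and we pick one at random. This completes the proof of Theorem 1. ∎

## 5 Proving Lemma 3.1

### 5.1 Setting up the algorithm

We process the vertices other than $t$ in uniformly random order. Vertices already processed are *finished*. A *stop vertex* is a finished vertex or $t$.

Every vertex $u\ne t$ stores a *list* of important cuts of $u$ of size at most $j$. The list always contains all those of size less than $j$. If $u$ is finished, it also contains all those of size $j$. Scanning a list takes time $2^{O(j)}$. All ties below are broken by a fixed rule.

### 5.2 Finding useful arcs and testing cuts

Let $v$ be the vertex being processed. The first procedure proposes arcs for extending a set $B_0$ of fewer than $j$ breakable arcs.

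**Procedure Extend$(v,B_0)$.** Let $K$ be the set of vertices with an important cut contained in $B_0$, and let $D'=D-B_0-K$. We do not construct $D'$. Membership in $K$ is read from the lists when needed.

1. If $v\in K$, return $\emptyset$. Search $D'$ from $v$ until a stop vertex is discovered, and return $\emptyset$ if none is. Otherwise let $v=v_0,\dots,v_l$ be the path found. Record the vertex $v_l$ and the arc $v_{l-1}v_l$.

2. Start with the zero flow in $D'$, where breakable arcs have capacity $1$ and the others have infinite capacity. For $i=0,\dots,l-1$, do the following as long as the residual graph has a path from $\{v_0,\dots,v_i\}$ to a stop vertex: augment by one unit along the path, record its last vertex, and if $i\ge1$ record the arc $v_{i-1}v_i$. End this step as soon as the flow has value $j+1$.

3. For each recorded vertex $u\ne t$, look for a set $H_u$ of at most $j$ breakable arcs outside $B_0$ that meets every cut in the list of $u$. A bounded search tree does this in time $(2j)^{O(j)}$. Return the union of the sets found and the recorded breakable arcs.

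In Step 2 we run only one search between consecutive augmentations. When it is exhausted, we increase $i$ and resume it from $v_i$. Thus the procedure runs at most $j+2$ searches, each of which ends no later than its first stop vertex. It returns $O(j^2)$ arcs.

**Lemma 5.1.** *If $B$ is an important cut of $v$ of size $j$ and $B_0\subsetneq B$, then Extend$(v,B_0)$ returns an arc of $B\setminus B_0$.*

*Proof.* The set $X=\mathrm{sh}(B)$ is closed, and $K=\mathrm{sh}(B_0)\subseteq X$ by Lemma 2.1(d). By minimality of $B$, the vertex $v$ reaches $t$ in $D'$. So Step 1 finds a path.

Suppose some recorded vertex $u$ lies in $X$. Then $u$ is finished and $u\notin\mathrm{sh}(B_0)$, so $H_u$ exists by Lemma 2.2. By Lemma 2.1(c), the list of $u$ contains a subset of $B$. Therefore $H_u$ contains an arc of $B\setminus B_0$.

Now suppose that no recorded vertex lies in $X$. Let $v_{i-1}v_i$ be the first arc of the path that leaves $X$. It belongs to $B\setminus B_0$, and we show that it is recorded. This is clear if $i=l$, so let $i<l$.

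All flow sent before iteration $i$ starts in $X$ and ends outside $X$. Its value $f$ is therefore at most $j$, and iteration $i$ is reached. Suppose it makes no augmentation. Let $Y$ be the set reachable from $\{v_0,\dots,v_i\}$ in the residual graph. It contains no stop vertex.

Write $d'$ for the cut function of $D'$, and put $X'=X\setminus K$. Then $d'(Y)=f$. Also $d'(X'\cap Y)\ge f$, because this set contains all sources of the flow and none of its ends. Submodularity gives
$$d'(X'\cup Y)\le d'(X')\le|B|-|B_0|.$$
Every arc of $D$ leaving $K$ is in $B_0$. Hence $d(X\cup Y)\le|B|=d(X)$. Since $v_i\in Y\setminus X$, this contradicts the fact that $X$ is closed. ∎

The second procedure tests membership in $\mathrm{sh}(B)$ for a set $B$ of at most $j$ breakable arcs.

**Procedure Test$(x,B)$.** Run a depth-first search from $x$ in $D-B$. Treat each discovered vertex, including $x$, as follows.

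- If its list contains a subset of $B$, *skip* it.
- Otherwise, if it is a stop vertex, halt and answer no.
- Otherwise, *expand* it, that is, explore its outgoing arcs.

If the search is exhausted, answer yes.

Suppose that $|B|=j$ and some skipped vertex has $B$ itself in its list. Then we also perform an *update*. If the answer was yes, add $B$ to the list of every expanded vertex. If it was no, add $B$ to the list of every expanded vertex that cannot reach the final stop vertex along the arcs scanned.

**Lemma 5.2.** *The answer yes implies $x\in\mathrm{sh}(B)$. If $B$ is an important cut of some vertex, the converse also holds. An update adds $B$ to exactly the expanded vertices in $\mathrm{sh}(B)$, and $B$ is a new important cut in each of their lists.*

*Proof.* Skipped vertices lie in $\mathrm{sh}(B)$, which gives the first statement.

Let $B$ be important for some vertex, as is the case whenever an update occurs. Then $X=\mathrm{sh}(B)$ is closed. By Lemma 2.1(c), every discovered finished vertex in $X$ is skipped. So the search can answer no only at a vertex outside $X$, which is unreachable from $X$ in $D-B$. This proves the second statement, and shows that an update covers every expanded vertex in $X$.

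An expanded vertex outside $X$ has a path to $t$ in $D-B$ that avoids $X$. Follow it to the first vertex whose exploration was not completed. That vertex is the final stop vertex or lies on the search stack. So the expanded vertex reaches the final stop vertex along scanned arcs, and is not updated.

Finally, an expanded vertex in $X$ has an important cut contained in $B$. This cut is missing from its list, so it has size $j$ and equals $B$. ∎

### 5.3 Proving the main lemma

**Description of the algorithm.** To process $v$, start from $B_0=\emptyset$. While $|B_0|<j$, branch on adding each arc returned by Extend$(v,B_0)$. This produces $(2j)^{O(j)}$ sets of size $j$. Let $\mathcal C$ consist of those sets $B$ for which Test$(v,B)$ answers yes. Let $\mathcal C^+$ consist of $\mathcal C$ and the important cuts of $v$ of size less than $j$.

For $B\in\mathcal C$ and $B'\in\mathcal C^+\setminus\{B\}$, let $B_1$ be the set of arcs $xy\in B$ such that $xy\in B'$ or Test$(y,B')$ answers yes. Say that $B'$ *beats* $B$ if $|B_1|\ge|B'|$. Add the unbeaten members of $\mathcal C$ to the list of $v$, and declare $v$ finished.

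**Correctness.** By Lemmas 5.1 and 5.2, all members of $\mathcal C^+$ are cuts of $v$, and they include every important cut of $v$ of size at most $j$.

Suppose $B\in\mathcal C$ is not important. Take a minimal cut $B^-\subseteq B$ of $v$, and apply Lemma 2.1(e) to obtain an important cut $B'$. Then $B'\neq B$, and every arc of $B^-$ is in $B'$ or has its head in $\mathrm{sh}(B')$. Test answers correctly for $B'$, so $|B_1|\ge|B^-|\ge|B'|$. Thus $B$ is beaten.

Suppose instead that $B$ is important and $B'$ beats it. Put $X=\mathrm{sh}(B)$ and $X'=\mathrm{sh}(B')$. Then
$$\partial(X\cup X')\subseteq(B\setminus B_1)\cup B',$$
so $d(X\cup X')\le d(X)$. As $X$ is closed, $X\cup X'=X$. The inclusion now gives $B_1\subseteq B'$, and hence $B'=B_1\subseteq B$. By minimality $B'=B$, a contradiction.

So the list of $v$ is computed exactly.

**Running time analysis.** Vertices that receive a cut in an update are charged to that list entry. There are at most $4^jn$ entries, so the total cost of expanding these vertices is $2^{O(j)}n$.

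To bound the remaining work for $v$, we use *reference searches*. These are the searches made by Extend, together with two depth-first searches from $x$ in $D-B$ for each call Test$(x,B)$:

1. one that skips exactly the vertices with an important cut of size less than $j$ contained in $B$;
2. one that skips exactly the vertices of $\mathrm{sh}(B)$.

Each halts at its first unskipped stop vertex. The two searches for Test are used only in the analysis.

A call to Test without an update coincides with the first of them. In a call with an update, the expanded vertices in $\mathrm{sh}(B)$ are charged. The other expanded vertices are those of the second search, because no arc of $D-B$ leaves $\mathrm{sh}(B)$. So the reference searches account for all uncharged work.

View a reference search as asking, for each unskipped vertex other than $t$ that it discovers, whether that vertex is finished. The whole sequence of reference searches is determined by $v$ and the answers to these questions. To see this, note that the list of a finished vertex does not depend on the order. Moreover, the answer of Test$(x,B)$ is the true answer if $B$ is important for some vertex, and is determined by the first reference search otherwise.

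Let $q=(2j)^{O(j)}$ bound the number of reference searches. At most $q$ questions are answered yes. Suppose $v$ is the $i$-th vertex in the order. Conditioned on $v$, the finished set is a uniformly random set of $i-1$ other non-sink vertices. If $i\ge2q+2$, every question about a new vertex is answered yes with conditional probability at least
$$\frac{i-1-q}{n}\ge\frac{i}{2n}.$$
So the expected number of distinct vertices asked about is at most $2qn/i$. For smaller $i$, it is at most $n=O(qn/i)$.

Each expanded vertex has at most two outgoing arcs and at most $j+1$ reverse residual arcs, and so costs $2^{O(j)}$ time per search. Marks and flows are cleared by revisiting only the vertices touched. The expected uncharged time for the $i$-th vertex is therefore $(2j)^{O(j)}n/i$. Summing over $i$ gives $(2j)^{O(j)}n\log n$, which proves Lemma 3.1. ∎

## 6 Conclusions

For fixed $k$, the important cuts of all vertices of a digraph can be found in near-linear time. As a result, shadow removal is no longer a quadratic step, and Multicut, Directed Multiway Cut and DSFVS have near-linear time parameterized algorithms. Theorem 3 is not specific to these problems, and can be used wherever an optimal solution may be taken to be closest. We leave three questions open.

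- Can the factor $\log m$ in Theorem 2 be removed?
- Is there a deterministic near-linear time algorithm?
- Can the dependence on $k$ in Theorem 2 be reduced to $2^{O(k)}$?
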